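# Levitation of core-annular flow in a horizontal pipe

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that interfacial waves can hold a buoyant fluid core away from the wall of a horizontal pipe. For any two viscous fluids and all volume fractions outside a discrete set, we construct three-dimensional periodic travelling waves of the two-phase Navier–Stokes equations with surface tension and weak transverse gravity. When the outer fluid forms a thin film, we compute the lift to leading order and show that the waves are asymptotically stable under perturbations of the same period. The results include Stokes flow, so inertia is needed neither to levitate the core nor to centre it. The main step is a reduction of the free-boundary problem which is analytic uniformly in the film thickness.

## 1. Introduction

Heavy oil can be pumped cheaply through a pipe if a film of water separates it from the wall. Such *core-annular flows* persist in horizontal pipes, even though the oil is lighter than the water and might be expected to rise until it touches the top. Explaining what holds the core in place is known as the *levitation problem* [13].

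It is agreed that waves on the interface are responsible, but the mechanism has been disputed. Ooms and his collaborators attributed the lift to viscous lubrication forces [17, 18]. Bai, Kelkar and Joseph [4] proposed instead that inertia is necessary, both to levitate a buoyant core and to centre a neutrally buoyant one. The evidence on each side comes from reduced models and computations. To our knowledge, no levitated solution of the underlying free-boundary problem has been shown to exist, with or without inertia.

In this paper we construct such solutions and, for thin films, prove their stability. We prescribe the amplitude of the wave and the eccentricity of the core, and solve for the wavespeed, the wavenumber and the strength of gravity. The difficulty is to show that the gravity so obtained is not zero. We do this by passing rigorously to a thin-film limit, in which the lift first appears at fourth order in the amplitude.

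### 1.1. The core-annular flow problem

We use cylindrical coordinates $(r,\theta,z)$, with $r\cos\theta$ measuring height. The core $\Omega_1$ and the film $\Omega_2$ are separated by an interface $\Gamma$. Its unit normal $\nu$ points into the film, its curvature is $H=\operatorname{div}\nu$, and its normal velocity is $V_\Gamma$.

Choose units in which the pipe radius, the surface tension and the viscosity of the film equal $1$. The viscosity is then $\mu=\lambda>0$ in $\Omega_1$ and $\mu=1$ in $\Omega_2$, and the density is $\rho=\rho_j$ in $\Omega_j$. After removing the hydrostatic pressure and the driving pressure gradient $G$, the equations are
$$
\begin{cases}
\rho(\partial_tu+u\cdot\nabla u)-\operatorname{div}(2\mu Du)+\nabla p=Ge_z,\quad \operatorname{div}u=0&\text{in }\Omega_1\cup\Omega_2,\\
[u]=0,\quad [2\mu Du-pI]\nu=(H-Br\cos\theta)\nu,\quad V_\Gamma=u\cdot\nu&\text{on }\Gamma,\\
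u=0&\text{on }r=1.
\end{cases}\tag{1.1}
$$
Here $Du$ is the symmetric part of $\nabla u$, and brackets denote the film value minus the core value. The Bond number $B$ is $\rho_2-\rho_1$ times the dimensionless gravity, and we treat it as an independent parameter. Throughout, $\lambda,\rho_1,\rho_2$ are fixed, with either $\rho_1,\rho_2>0$ or $\rho_1=\rho_2=0$. The second case is *Stokes flow*, which retains buoyancy but has no inertia.

All solutions are periodic in $z$. We write the interface as
$$
r^2=1-2\delta h(\theta,z,t),\qquad \operatorname{mean}h=1,\qquad 0<\delta<\tfrac12,
$$
so that $2\delta$ is the volume fraction of the film. A *levitated wave* is a classical solution, steady in a frame moving along the pipe, with $0<h<1/(2\delta)$ everywhere.

When $B=0$ there is a concentric solution with $h=1$, core radius $a=\sqrt{1-2\delta}$, and
$$
u=W(r)e_z,\qquad \mu W'=-Gr/2,\qquad W(1)=0.
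$$
When $B\neq0$, no solution is independent of both $z$ and $t$. Indeed, testing (1.1) with the transverse part of $u$ would show that this part vanishes. Then $H-Br\cos\theta$ would be constant on $\Gamma$, and integration against the vertical component of $\nu$ would give $B=0$.

### 1.2. Thin-film equation

Set
$$
G=\tfrac23S\delta^2,\qquad B=\delta\beta,\qquad T=\tfrac13\delta^3t.\tag{1.2}
$$
As $\delta\to0$, lubrication theory formally leads to
$$
h_T+Shh_z+\nabla_\parallel\cdot\big(h^3\nabla_\parallel(\Delta_\parallel h+h-\beta\cos\theta)\big)=0,\qquad \nabla_\parallel=(\partial_\theta,\partial_z).\tag{1.3}
$$
The axisymmetric version with $\beta=0$ is classical [9, 12, 15]. We justify the steady form of this limit in Lemma 3.4. All of our theorems concern the full problem (1.1).

### 1.3. Statement of main results

The first result does not require a thin film.

**Theorem 1.1** (Levitation). *There is a set $\mathcal E\subset(0,\frac12)$, with no accumulation point in $[0,\frac12)$, such that the following holds. If $\delta\notin\mathcal E$ and $G\ne0$ is sufficiently small, then there is $B_0>0$ such that (1.1) has a levitated wave for every $|B|<B_0$. For Stokes flow, this holds for all $G$ outside a discrete subset of $\mathbb R$.*

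For thin films we can quantify the lift. Below, $\zeta$ is the $2\pi$-periodic phase of the wave.

**Theorem 1.2** (Lift law). *Fix $S\neq0$. For each sufficiently small $A>0$ there are $\delta_0,\varepsilon_0>0$ such that, for $\delta<\delta_0$ and $G=\frac23S\delta^2$, there is an analytic curve of levitated waves, parameterised by $|\varepsilon|<\varepsilon_0$, with*
$$
h=1+A\cos\zeta-\varepsilon\cos\theta+O(A^2+\varepsilon^2)
$$
*and, uniformly in $\varepsilon$,*
$$
\lim_{\delta\to0}\frac B\delta=\varepsilon\Big(\frac{81}{640}S^2A^4+O(A^6+\varepsilon^2)\Big).\tag{1.4}
$$
*Moreover, $B$ is odd in $\varepsilon$ and $\partial_\varepsilon B\geq\frac1{10}\delta S^2A^4$.*

To leading order, $\delta\varepsilon$ is the upward displacement of the core. Thus the core is displaced in the direction of buoyancy, and the waves push it back towards the axis. Our last result shows that this balance is dynamically stable. Distances in its statement are measured after the flattening of Section 2.1.

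**Theorem 1.3** (Stability). *There is an integer $\ell$ with the following property. In Theorem 1.2, take $A$ and then $\varepsilon_0,\delta_0$ sufficiently small, and fix one of the waves. Consider initial data with the same period and volume fraction, whose velocity is continuous, divergence free and zero on the wall. Suppose that their distance $d$ from the wave, in $C^\ell$ for the interface and for the velocity in each phase, is sufficiently small.*

*Then (1.1) has a global solution with these data, and its interface never meets the wall. The distance in $C^5\times H^1$ from this solution to an axial translate of the wave is $O(de^{-\kappa T})$, with $\kappa>0$ independent of $\delta$. For Stokes flow, only the initial interface is prescribed.*

In Theorem 1.3 the momentum equation holds in the weak form (2.1). The perturbations need not have any symmetry.

Applied to Stokes flow, these theorems give a stably levitated core when $\varepsilon\ne0$ and a stably centred one when $\varepsilon=0$, for every viscosity ratio. Inertia is therefore not necessary for either effect. We stress that $\delta_0$ depends on $\lambda$, that $B$ is small, and that the period is fixed. We make no claim about which mechanism dominates at the Reynolds numbers computed in [4].

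### 1.4. Review of previous work

Experiments on wavy cores are described in [3], and the subject is surveyed in [13]. Ooms et al. [17] obtained a lubrication lift on a rigid core with a prescribed asymmetric profile. Ooms, Vuik and Poesio [18] allowed the waves to evolve in a lubrication model whose core has a solid centre, and computed steady eccentric flows. These are the closest precedents for our conclusion about inertia. The case for an inertial mechanism was made in [4, 8], and [16] studies the levitation force numerically.

Weakly nonlinear axisymmetric waves were treated formally by Chen and Joseph [7]. Frenkel et al. [9] found that shear can saturate the capillary instability of a thin film. Axisymmetric model equations are studied further in [6, 15].

On the rigorous side, Renardy and Joseph [20] considered Hopf bifurcation in planar two-layer flow. Abraham and Wheeler [1] constructed viscous roll waves on an incline, using Hale's multiparameter bifurcation method [11] to compensate for the lack of reflection symmetry. We free parameters in the same way, with gravity as an additional unknown. Thin-film equations in rotating cylinders, which also have a neutral family of eccentric interfaces, are analysed in [14, 19]. The lubrication limit for one-phase Stokes flow was justified in [10]. Our divergence-preserving flattening and our use of the Laplace transform follow Beale [5].

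### 1.5. Outline of the paper

Section 2 moves the problem to a fixed domain. Section 3 eliminates the velocity, uniformly in $\delta$, and identifies the thin-film limit. Section 4 constructs a two-parameter family of waves, and Section 5 proves the theorems. The constant in (1.4) is computed in Appendix A.

## 2. Preliminaries

### 2.1. Reformulation in a fixed domain

The momentum equation and the stress condition have the weak form
$$
\int\rho(\partial_tu+u\cdot\nabla u)\cdot\varphi+\int2\mu Du:D\varphi+\int_\Gamma(H-Br\cos\theta)\,\varphi\cdot\nu=G\int\varphi_z.\tag{2.1}
$$
Here $\varphi$ is any periodic divergence-free field vanishing on the wall, and integrals are over one period.

Let $y=(1-r^2)/(2\delta)$, so that the wall is $y=0$ and the interface is $y=h=:1+\eta$. Our reference pipe has coordinates $(r,\theta,\zeta)$, period $2\pi$ in $\zeta$, and interface $y=1$. For $\xi=(m,n)\in\mathbb Z^2$, let $f_\xi$ be the coefficient of $e^{i(m\theta+n\zeta)}$ in $f$. Vectors and tensors are expanded through their cylindrical components. Put
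$$
\langle\xi\rangle=1+|\xi|,\qquad b=1+\delta|\xi|,\qquad w=\langle\xi\rangle b^{-3/2}.
$$
We will often use
$$
\delta\langle\xi\rangle\le b\le\langle\xi\rangle,\qquad \langle\xi\rangle w^2\geq1,\qquad \delta w\le1.\tag{2.2}
$$

Let $y_0=\frac12\min\{1,\frac1{2\delta}-1\}$, and fix a real $\chi\in C_c^\infty(-y_0,y_0)$ with $\chi(0)=1$. Define $\psi$ by $\psi_\xi=\delta\chi(b(y-1))\eta_\xi$. It is supported in the layer $\Sigma=\{0<y<1+y_0\}$, which stays away from the axis. Given a wavenumber $k$ and a speed $c=c(T)$, set
$$
\Theta(r,\theta,\zeta)=\Big(R,\ \theta,\ \frac\zeta k+\int_0^Tc\Big),\qquad R=\sqrt{r^2-2\psi}.
$$
For small $\eta$, this diffeomorphism takes the reference interface to $\Gamma$. In the frame $(e_r,e_\theta,e_z)$ its derivative is
$$
F=\begin{pmatrix}R_r&R_\theta/r&R_\zeta\\0&R/r&0\\0&0&1/k\end{pmatrix}.
$$
With $Q=F/\det F$, we write
$$
u\circ\Theta=QU,\qquad U=We_z+\delta^{5/2}v,\qquad \mathcal DU:=(\nabla u)\circ\Theta=\nabla(QU)F^{-1},
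$$
and transform test fields by the same matrix $Q$. This Piola transform preserves incompressibility and the flux through the interface.

Let $\mathfrak a_\eta$ be the transformed viscous form, and define
$$
\gamma v=\delta^{-3/2}a\,v_r|_{r=a},\qquad \mathsf d=\partial_T-ck\partial_\zeta,\qquad P=\frac{H-1/a}\delta-\beta R|_{r=a}\cos\theta.
$$
The right-hand side of (2.1) becomes $(G/k)\int\varphi_z=\mathfrak a_0(We_z,\varphi)$, whatever $\eta$ is. Hence (1.1) becomes
$$
\begin{gathered}
\mathsf d\eta+3k\gamma v=0,\\
\mathfrak a_\eta(v,\varphi)+\delta^{-5/2}(\mathfrak a_\eta-\mathfrak a_0)(We_z,\varphi)+\int P\,\gamma\varphi\,d\theta\,d\zeta+\mathcal I(\varphi)=0,
\end{gathered}\tag{2.3}
$$
where
$$
\mathcal I(\varphi)=\delta^{-5/2}\int\rho\Big[\tfrac{\delta^3}3\mathsf d(QU)+(\mathcal DU)\big(QU-\tfrac{\delta^3}3(\mathsf dR)e_r\big)\Big]\cdot F\varphi.
$$
We call these the kinematic and momentum equations.

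### 2.2. Functional framework

Fix an integer $s\ge4$. On the reference pipe set
$$
|f|_p=\sum_\xi\langle\xi\rangle^s\|f_\xi\|_{L^p},
$$
adding a subscript $\Sigma$ when the norms are taken over the layer. Then $|fg|_p\lesssim|f|_\infty|g|_p$.

Let $\mathcal V_\xi$ consist of the divergence-free $H^1$ fields of mode $\xi$ vanishing on the wall, with norm $\|\nabla v\|_{L^2}$. Let $\mathcal V$ and $\mathcal V'$ be the $\ell^1$ sums, with weight $\langle\xi\rangle^s$, of these spaces and of their antiduals. On the interface we use
$$
\|\eta\|_{\mathcal X}=\sum\langle\xi\rangle^{s+2}w|\eta_\xi|,\qquad
\|P\|_{\mathcal P}=\sum\langle\xi\rangle^{s}w|P_\xi|,\qquad
\|f\|_{\mathcal Y}=\sum\langle\xi\rangle^{s}w^{-1}|f_\xi|.
$$
Elements of $\mathcal X$ and $\mathcal Y$ have mean zero unless stated otherwise. These three norms also make sense at $\delta=0$.

By (2.2), both the inclusion and $\partial_\zeta$ are bounded from $\mathcal X$ to $\mathcal Y$. The weight of $\mathcal P$ is $\langle\xi\rangle^{s-1/2}(\langle\xi\rangle/b)^{3/2}$. Since $(1+t)/(1+\delta t)$ is increasing, concave and at least $1$, the space $\mathcal P$ is an algebra uniformly in $\delta$.

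Implicit constants are independent of $\delta\le\frac14$ and of $(c,S)$ in a bounded set. For larger $\delta$ they may depend on $\delta$. A family of maps is *uniformly analytic* if its members extend holomorphically to balls of a common radius with a common bound. The implicit function theorem preserves this property when the relevant inverse is uniformly bounded.

## 3. Uniform estimates

### 3.1. Estimates for the flattening

For $v\in\mathcal V_\xi$, integration from the wall and the Poincaré and Sobolev inequalities give
$$
\delta^{-1}\|v\|_{L^2(\Sigma)}+\delta^{-1/2}\|v\|_{L^\infty(\Sigma)}\lesssim\|\nabla v\|_{L^2(\Sigma)},\qquad
\langle\xi\rangle\|v\|_{L^2}+\|v\|_{L^4}\lesssim\|\nabla v\|_{L^2}.\tag{3.1}
$$
The next lemma explains the weight $w$.

**Lemma 3.1.** *The trace $\gamma$ vanishes on $\mathcal V_0$. For $\xi\ne0$, its norm on $\mathcal V_\xi$ is comparable to $w$.*

*Proof.* Incompressibility gives
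$$
av_r(a)=\int_a^1(imv_\theta+inrv_z)\,dr,
$$
so $|v_r(a)|\lesssim\delta^{3/2}|\xi|\,\|\nabla v\|_{L^2}$. Also,
$$
|v_r(a)|^2\lesssim\|v\|_{L^2}\|\nabla v\|_{L^2}\lesssim\langle\xi\rangle^{-1}\|\nabla v\|_{L^2}^2.
$$
Since $\delta^{3/2}w\asymp\min\{\delta^{3/2}|\xi|,|\xi|^{-1/2}\}$, the upper bound follows.

For the lower bound, take
$$
rv_r=\chi(b(y-1)),\qquad (v_\theta,rv_z)=i\xi|\xi|^{-2}\partial_r(rv_r).
$$
This field is divergence free, with $\gamma v=\delta^{-3/2}$ and $\|\nabla v\|_{L^2}\lesssim|\xi|^{-1}(b/\delta)^{3/2}$. ∎

**Lemma 3.2.** *We have*
$$
|\psi|_\infty+|\nabla\psi|_\infty+\delta^{1/2}|\nabla^2\psi|_2\lesssim\|\eta\|_{\mathcal X},\qquad
|\psi|_\infty+\delta^{1/2}|\nabla\psi|_2\lesssim\|\eta\|_{\mathcal Y}.\tag{3.2}
$$
*Near $(\eta,k)=(0,1/a)$, the operators $\mathcal D$ and $\mathfrak a_\eta$ are uniformly analytic. If $\mathcal D_0$ denotes $\mathcal D$ at $\eta=0$, then*
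$$
|(\mathcal D-\mathcal D_0)U|_2+\|(\mathfrak a_\eta-\mathfrak a_0)(U,\cdot)\|_{\mathcal V'}\lesssim\|\eta\|_{\mathcal X}\,|\nabla U|_{2,\Sigma}.\tag{3.3}
$$

*Proof.* The $j$th derivatives of the mode $\xi$ of $\psi$ are $O(\delta(b/\delta)^j|\eta_\xi|)$. They are supported in a shell of width $O(\delta/b)$. With (2.2), this gives (3.2).

Each of $F$, $F^{-1}$, $Q$ and $\det F$ differs from its constant value at $\eta=0$ by a power series in $(\psi,\nabla\psi)$ supported in $\Sigma$. These differences are $O(\|\eta\|_{\mathcal X})$ in $|\cdot|_\infty$, while $|\nabla Q|_2\lesssim\delta^{-1/2}\|\eta\|_{\mathcal X}$. The factor $\nabla Q$ only multiplies an undifferentiated field on $\Sigma$, so the $L^\infty$ bound in (3.1) recovers the loss of $\delta^{1/2}$.

The same estimates apply to the test field. Summing the resulting convolutions over the Fourier modes proves (3.3), for complex as well as real arguments. ∎

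### 3.2. Elimination of the velocity

We now consider steady solutions, with $c$ constant, in any of three regimes:

1. $\delta$ is small and $(c,S)$ is bounded;
2. $\delta$ is fixed and $(c,S)$ is small;
3. $\delta$ is fixed and $\rho=0$.

**Proposition 3.3.** *In each regime, for small $(\eta,k-1/a,\beta)$ the momentum equation has a unique small solution $v\in\mathcal V$. The map*
$$
\mathcal F_\delta(\eta,c,k,\beta,S)=ck\eta_\zeta-3k\gamma v\in\mathcal Y
$$
*is analytic. In regime 1, both $v$ and $\mathcal F_\delta$ are uniformly analytic, and setting $\rho=0$ changes them by $O(\delta^{3/2})$.*

*Proof.* By (1.2), $|\nabla W|_2\lesssim\delta^2$ and $|\nabla W|_{2,\Sigma}\lesssim\delta^{5/2}$. Lemma 3.2 therefore shows that the first two terms of the momentum equation are uniformly analytic with values in $\mathcal V'$.

The curvature is an analytic function of $k$ and $\delta(\eta,\nabla\eta,\nabla^2\eta)$, equal to $1/a$ at $\eta=0$. Hence $P$ is uniformly analytic with values in $\mathcal P$, and Lemma 3.1 handles the third term.

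Since $|\nabla U|_2\lesssim\delta^2$, Hölder's inequality and (3.1) give
$$
\|\mathcal I\|_{\mathcal V'}\lesssim\delta^{-5/2}(\delta^5+\delta^4)\lesssim\delta^{3/2}.
$$

At $\eta=\beta=0$, the equation is solved by $v=0$. Its derivative in $v$ there is $\mathfrak a_0$ plus an inertial term, which is small or zero in each regime. For real $k$, the form $\mathfrak a_0$ is uniformly coercive on each $\mathcal V_\xi$, by the identity $\int|\nabla u|^2=2\int|Du|^2$. The implicit function theorem now applies. ∎

A small real zero of $\mathcal F_\delta$ gives a weak travelling wave with interface in $C^{s+1,1/2}$. By standard elliptic regularity for the Stokes transmission problem [2], its velocity is $C^s$ up to the boundary of each phase. It is therefore a levitated wave.

### 3.3. The thin-film limit

Writing $\partial_z=k\partial_\zeta$, define
$$
\mathcal F_0=ch_z-Shh_z-\nabla_\parallel\cdot(h^3\nabla_\parallel P_0),\qquad P_0=\Delta_\parallel\eta+\eta-\beta\cos\theta.
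$$
This is a polynomial map between the spaces $\mathcal X$ and $\mathcal Y$ with $\delta=0$.

**Lemma 3.4.** *As $\delta\to0$, each Taylor coefficient of $\mathcal F_\delta$ at $\eta=\beta=0$, $k=1$ and real $(c,S)$, evaluated on trigonometric polynomials, converges mode by mode to that of $\mathcal F_0$.*

*Proof.* By Proposition 3.3 and Vitali's theorem, it suffices to prove weak convergence of $\mathcal F_\delta$ for real parameters and a fixed small real trigonometric polynomial $\eta$.

We work in the physical pipe with coordinates $(y,\theta,z)$, whose volume element is $\delta\,dy\,d\theta\,dz$. The estimates above give $\|\nabla(u-We_z)\|_{L^2}\lesssim\delta^{5/2}$. Put $\mathsf u_\delta=3\delta^{-3}(u_\theta/r,u_z)$. Along a subsequence, $\mathsf u_\delta$ and $\partial_y\mathsf u_\delta$ converge weakly in $L^2$ on bounded ranges of $y$. The limit $\mathsf u$ satisfies
$$
\mathsf u|_{y=0}=0,\qquad \partial_y\mathsf u-(S/\lambda)e_z\in L^2(\{y>2\}).\tag{3.4}
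$$
On the same ranges, $\delta^{-2}\nabla_\parallel u_r$ is bounded in $L^2$ and $\delta^{-2}u_r\to0$. Hence $\delta^{-2}\nabla_\parallel u_r\rightharpoonup0$.

Let $Z(y,\theta,z)\in\mathbb R^2$ be smooth, periodic and compactly supported in $y>0$, with $\int Z\,dy=0$. In (2.1) use the divergence-free field
$$
(\varphi_\theta/r,\varphi_z)=Z,\qquad r\varphi_r=\delta\int_0^y\nabla_\parallel\cdot Z\,dy.
$$
On $\Gamma$ it satisfies $\varphi\cdot\nu\,dS=\delta\,\nabla_\parallel\cdot\big(\int_0^hZ\,dy\big)\,d\theta\,dz$. Only the $r\theta$ and $rz$ entries of $D\varphi$ are of order $\delta^{-1}$; the others are bounded. The inertial and forcing terms are $o(\delta^2)$, and $P\to P_0$ smoothly. Dividing (2.1) by $\delta^2$ and passing to the limit gives
$$
\frac13\int\mu\,\partial_y\mathsf u\cdot\partial_yZ=\int_{\{y<h\}}\nabla_\parallel P_0\cdot Z.
$$

Thus $\partial_y(\mu\partial_y\mathsf u)+3\cdot\mathbf 1_{\{y<h\}}\nabla_\parallel P_0$ is independent of $y$. In particular, $\partial_y\mathsf u$ is affine in $y$ for $y>h$, and (3.4) forces $\mu\partial_y\mathsf u=Se_z$ there. Consequently $\partial_y\mathsf u=Se_z+3(h-y)\nabla_\parallel P_0$ for $y<h$, and
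$$
\int_0^h\mathsf u\,dy=\tfrac12Sh^2e_z+h^3\nabla_\parallel P_0.
$$
Incompressibility gives the exact identity $3k\gamma v=\nabla_\parallel\cdot\int_0^h\mathsf u_\delta\,dy$. The limit does not depend on the subsequence, so the lemma follows. ∎

## 4. Bifurcation from concentric flow

### 4.1. Linear theory

At $\eta=\beta=0$, the derivative $D_\eta\mathcal F_\delta$ is a Fourier multiplier $L(\xi)$. We call the four modes with $|\xi|=1$ *critical*, and those with $|\xi|>1$ *noncritical*.

**Lemma 4.1.** *For $\rho=0$ and real parameters,*
$$
L(\xi)=3ka^{-3}M(\xi)(1-m^2-a^2k^2n^2)+i\big(ckn+S\,l(\xi)\big),\tag{4.1}
$$
*where $M(\xi)\asymp w^2$ and $l(\xi)\in\mathbb R$ do not depend on $(c,S)$. In all three regimes, for real parameters with $k$ near $1/a$,*
$$
-\operatorname{Re}L(\xi)\asymp|L(\xi)|\asymp\langle\xi\rangle^2w^2\qquad\text{for noncritical }\xi.\tag{4.2}
$$

*Proof.* Let $\rho=0$. The solution of $\mathfrak a_0(v,\varphi)+\int P\gamma\varphi=0$ satisfies $\gamma v_\xi=-M(\xi)P_\xi$, where
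$$
M(\xi)=4\pi^2\sup_{\varphi\in\mathcal V_\xi}\frac{|\gamma\varphi|^2}{\mathfrak a_0(\varphi,\bar\varphi)}.
$$
Lemma 3.1 gives $M\asymp w^2$. The linearisation of $P$ has symbol $a^{-3}(1-m^2-a^2k^2n^2)$, which proves (4.1) for $S=0$.

The remaining contribution is linear in $S$. By reflection in $\theta$, its symbol is even in $m$. Reflection in $\zeta$ reverses $S$, so the symbol is odd in $n$. As it belongs to a real operator, it must be purely imaginary.

The upper bound in (4.2) follows from Proposition 3.3, and the lower bound from (4.1). Inertia changes $L/(\langle\xi\rangle^2w^2)$ by $O(\delta^{3/2})$ in regime 1 and by $O(|c|+|S|)$ in regime 2, so (4.2) persists. ∎

### 4.2. A two-parameter family of waves

**Proposition 4.2.** *In each regime, and for small real $(A,\varepsilon)$, the equation $\mathcal F_\delta=0$ has a solution*
$$
\eta=A\cos\zeta-\varepsilon\cos\theta+\eta^\perp,\qquad (c,k,\beta)=(c_\delta,k_\delta,\beta_\delta)(A,\varepsilon,S),
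$$
*where $\eta^\perp=O(A^2+\varepsilon^2)$ contains only noncritical modes. The solution is analytic in $(A,\varepsilon,S)$ and locally unique when $A\ne0$. The function $\beta_\delta$ is even in $A$ and odd in $\varepsilon$. In regime 1 the solution is uniformly analytic, and $(c_\delta,k_\delta,\beta_\delta)\to(c_0,k_0,\beta_0)$ uniformly on a fixed complex neighbourhood.*

*Proof.* For $\alpha\in\mathbb C$, write
$$
\eta=\operatorname{Re}(\alpha e^{i\zeta})-\varepsilon\cos\theta-\varepsilon'\sin\theta+\eta^\perp.
$$
By (4.2), the noncritical part of $\mathcal F_\delta=0$ determines $\eta^\perp$ analytically. It vanishes to second order in $(\alpha,\varepsilon,\varepsilon',\beta)$. The critical part of $\mathcal F_\delta$ then has the form
$$
\operatorname{Re}(\Phi_0e^{i\zeta})-\Phi_1\cos\theta-\Phi_2\sin\theta.
$$

In regime 1, the reduced map $\Phi=(\Phi_0,\Phi_1,\Phi_2)$ is uniformly analytic. Frequencies add in products, so a Taylor coefficient of $\eta^\perp$ of order $j$ is a trigonometric polynomial of degree at most $j$. By induction and Lemma 3.4, all Taylor coefficients of $\eta^\perp$ and $\Phi$ converge as $\delta\to0$. Hence $\Phi$ converges uniformly, on a fixed complex neighbourhood, to the reduced map for $\mathcal F_0$.

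We now use the symmetries. Translation in $\zeta$ gives $\Phi_0=\alpha g$, where $g,\Phi_1,\Phi_2$ depend on $\alpha$ only through $|\alpha|^2$. Reflection in $\theta$ gives $\Phi_2=0$ when $\varepsilon'=0$. In that case, rotation by $\pi$ shows that $g$ is even and $\Phi_1$ is odd in $(\varepsilon,\beta)$.

Set $\alpha=A$ and $\varepsilon'=0$. It remains to solve the three real equations $g=0$, $\Phi_1=0$ for $(c,k,\beta)$. At $A=\varepsilon=\beta=0$ and $\rho=0$,
$$
g=L(0,1),\qquad \Phi_1=0,\qquad \partial_\beta\Phi_1=3kaM(1,0)>0.
$$
By (4.1), $g$ vanishes at $k=1/a$ and a unique $c$, and the Jacobian in $(c,k,\beta)$ is invertible there. This settles regime 3. It also settles regime 2, because inertia does not alter this Jacobian at $c=S=0$.

For $\delta=0$, the corresponding formulas are
$$
g=ik(c-S)+k^2(1-k^2),\qquad\partial_\beta\Phi_1=1.\tag{4.3}
$$
The Jacobian at $(c,k,\beta)=(S,1,0)$ is again invertible. Regime 1 now follows from the uniform convergence of $\Phi$. The parity of $\beta_\delta$ follows from uniqueness. ∎

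The next lemma is proved in Appendix A.

**Lemma 4.3.** *For $\delta=0$ and $\varepsilon=0$,*
$$
c_0=S-\tfrac38SA^2+O(A^4),\qquad k_0^2=1-\tfrac1{48}S^2A^2+O(A^4),\qquad \partial_\varepsilon\beta_0=\tfrac{81}{640}S^2A^4+O(A^6).
$$

## 5. Proof of main results

### 5.1. Existence

*Proof of Theorem 1.2.* Apply Proposition 4.2 in regime 1, with $B=\delta\beta_\delta$. Lemma 4.3 and parity give (1.4). Derivatives of $\beta_\delta$ also converge, and $\frac{81}{640}>\frac1{10}$. The lower bound on $\partial_\varepsilon B$ follows by choosing first $A$ and then $\varepsilon_0,\delta_0$. ∎

*Proof of Theorem 1.1.* For $\delta\in(0,\frac12)$, let $K(\delta)$ be the coefficient of $\varepsilon A^4S^2$ in $\beta_\delta$. By Proposition 4.2 and Lemma 4.3, $K(\delta)\to\frac{81}{640}$ as $\delta\to0$.

We claim that $K$ is analytic. Fix $\delta$, and repeat the construction in regime 2 while allowing $\eta$ to have a small mean $\bar\eta$. Since $\mathcal F_\delta$ still has mean zero, $\bar\eta$ is simply another analytic parameter.

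The resulting waves have volume fraction $2\delta'$, where $\delta'=\delta(1+\bar\eta)$. Describing them in terms of $\delta'$ divides $A,\varepsilon,\beta$ by $1+\bar\eta$ and divides $S$ by $(1+\bar\eta)^2$. For a given interface and small speed, the energy estimate shows that the steady equation (2.1) has at most one solution that is small in $H^1$. The velocity is therefore independent of the flattening. By local uniqueness, these are the waves that Proposition 4.2 gives for $\delta'$, which proves the claim.

Let $\mathcal E$ be the zero set of $K$. It has no accumulation point in $[0,\frac12)$. If $\delta\notin\mathcal E$, the coefficient of $\varepsilon A^4$ in $\beta_\delta$ is an analytic function of $S$ that is not identically zero. It is thus nonzero for small $S\ne0$. For Stokes flow it is analytic on all of $\mathbb R$, and so is nonzero outside a discrete set.

For such $S$, choose a small $A>0$ with $\partial_\varepsilon\beta_\delta(A,0,S)\neq0$. Then $\varepsilon\mapsto\delta\beta_\delta$ covers a neighbourhood of $0$. ∎

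### 5.2. Spectral stability

Let $X_*=(\eta,v)$ be a wave from Theorem 1.2. For small $A,\varepsilon,\delta$, running the construction with a larger $s$ gives the same wave. We may therefore assume any fixed amount of regularity. In particular, $X_\zeta:=\partial_\zeta X_*\in\mathcal X\times\mathcal V$.

Linearise (2.3) at $X_*$, replace $\partial_T$ by $\omega$, and put $\tilde\omega=\delta^3\omega/3$. This gives the operator
$$
\mathcal T(\omega)(\dot\eta,\dot v)=\Big(\omega\dot\eta-ck\dot\eta_\zeta+3k\gamma\dot v,\ \ (\mathcal A+\tilde\omega\mathfrak m)\dot v+(\mathcal B+\tilde\omega\mathfrak n)\dot\eta\Big).
$$
Here $\mathcal A$ and $\mathcal B$ are the derivatives of the steady momentum equation in $v$ and $\eta$, and
$$
\mathfrak m(\dot v,\varphi)=\int\rho\,Q\dot v\cdot F\varphi,\qquad
\mathfrak n(\dot\eta,\varphi)=\delta^{-5/2}\int_\Sigma\rho\big(\dot QU-\dot R(\mathcal DU)e_r\big)\cdot F\varphi.
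$$
Define $\mathcal V_\omega$ and $\mathcal V'_\omega$ as before, but with the norm
$$
\|\varphi\|_\omega^2=\|\nabla\varphi\|_{L^2}^2+|\tilde\omega|\,\|\rho^{1/2}\varphi\|_{L^2}^2
$$
on each mode.

**Proposition 5.1.** *If $A$ and then $\varepsilon_0,\delta_0$ are small enough, there is $\kappa>0$, independent of $\delta$, such that $\mathcal T(\omega)$ is invertible for $\operatorname{Re}\omega\ge-\kappa$, $\omega\neq0$. The inverse has a simple pole at $0$, and $\ker\mathcal T(0)=\operatorname{span}\{X_\zeta\}$. For $|\omega|\ge1$ in this half-plane,*
$$
\|\dot\eta\|_{\mathcal X}+|\omega|\|\dot\eta\|_{\mathcal Y}+\|\dot v\|_{\mathcal V_\omega}\lesssim\|\mathcal T(\omega)(\dot\eta,\dot v)\|_{\mathcal Y\times\mathcal V'_\omega}.\tag{5.1}
$$

*Proof. Step 1: eliminating $\dot v$.* Let $\operatorname{Re}\omega\ge-1$. At $\eta=0$ we have $|(\mathfrak a_0+\tilde\omega\mathfrak m)(\varphi,\bar\varphi)|\gtrsim\|\varphi\|^2_\omega$. The Lax–Milgram lemma and a Neumann series then show that $\mathcal A+\tilde\omega\mathfrak m:\mathcal V_\omega\to\mathcal V_\omega'$ has a uniformly bounded inverse. It remains to invert
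$$
\mathcal K(\omega)=\omega-ck\partial_\zeta-3k\gamma(\mathcal A+\tilde\omega\mathfrak m)^{-1}(\mathcal B+\tilde\omega\mathfrak n).
$$

We have $|U|_{\infty,\Sigma}\lesssim\delta^3$ and $|\mathcal DU|_{2,\Sigma}\lesssim\delta^{5/2}$. By (3.2), $\delta^{1/2}|\dot Q|_2+|\dot R|_\infty\lesssim\|\dot\eta\|_{\mathcal Y}$. Applying (3.1) to the test field gives $\|\mathfrak n\|_{\mathcal Y\to\mathcal V'}\lesssim\delta$. The contribution of $\mathfrak n$ to $\mathcal K$ is therefore $O(\delta^4|\omega|)$ on $\mathcal Y$.

In the other terms, replacing $(\eta,v,\beta)$ by zero causes an error $O(A+|\varepsilon|)$ from $\mathcal X$ to $\mathcal Y$ and leaves a Fourier multiplier. On the mode $\xi$, the operators $\gamma$, $\mathfrak m$ and $\mathcal B$ then have norms $O(w)$, $O(\langle\xi\rangle^{-2})$ and $O(\langle\xi\rangle^2w)$. By the resolvent identity and (2.2), the multiplier is
$$
\omega-L(\xi)+O(\delta^3w^2|\omega|)=\omega-L(\xi)+O(\delta|\omega|).
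$$

*Step 2: away from the origin.* By (4.2), there is a fixed $r_0\in(0,\frac12)$ such that
$$
|\omega-L(\xi)|\gtrsim|\omega|+\langle\xi\rangle^2w^2
$$
for noncritical $\xi$ and $\operatorname{Re}\omega\ge-2r_0$. On critical modes $L=O(A+|\varepsilon|+\delta)$, so the same bound holds there when $|\omega|\geq r_0$. A Neumann series gives invertibility and (5.1) for these $\omega$.

*Step 3: near the origin.* For $|\omega|\le2r_0$, the noncritical block of $\mathcal K$ is invertible. Let $\mathcal S(\omega)$ be its $4\times4$ Schur complement, in the coordinates $(\operatorname{Re}\alpha,\operatorname{Im}\alpha,\varepsilon,\varepsilon')$. Since $\mathcal K(0)=-D_\eta\mathcal F_\delta$, the matrix $-\mathcal S(0)$ is the Jacobian of $\Phi$ in these coordinates.

Suppose first that $\varepsilon=0$. The blocks of $\mathcal K$ coupling critical and noncritical modes are $O(A)$, and $\partial_\omega\mathcal K=I+O(\delta^3)$. Rotation and reflection symmetry give
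$$
\mathcal S(\omega)=\begin{pmatrix}x_1&0\\x_2&0\end{pmatrix}\oplus\begin{pmatrix}x_3&0\\0&x_3\end{pmatrix}+\omega\big(I+O(A+\delta)\big),
$$
where the error has the same block structure, and
$$
x_1+ix_2=-2A^2\,\frac{\partial g}{\partial|\alpha|^2},\qquad x_3=-\partial_\varepsilon\Phi_1=\partial_\beta\Phi_1\,\partial_\varepsilon\beta_\delta.
$$

For $\delta=0$, inserting Lemma 4.3 and (4.3) into $g=0$ gives $\partial g/\partial|\alpha|^2=-\frac1{48}S^2+\frac38iS+O(A^2)$. Hence, for fixed small $A$ and all sufficiently small $\delta$,
$$
x_1\asymp A^2,\qquad |x_2|\lesssim x_1,\qquad x_3\asymp A^4,
$$
with $x_1,x_3>0$. For $\operatorname{Re}\omega\ge0$ it follows that
$$
\det\mathcal S(\omega)=\omega(\omega+x_1)(\omega+x_3)^2\big(1+O(A+\delta)\big).
$$

For every $\varepsilon$, translation invariance gives $\mathcal T(0)X_\zeta=0$, so $\det\mathcal S(0)=0$. Thus $\omega^{-1}\det\mathcal S(\omega)$ is uniformly analytic in $(\omega,\varepsilon)$. At $\varepsilon=0$ it is bounded away from zero on the closed right half-disc, uniformly in $\delta$. It therefore has no zeros with $|\omega|\le r_0$, $\operatorname{Re}\omega\ge-\kappa$ and $|\varepsilon|<\varepsilon_0$, for suitable $\kappa<r_0$ and $\varepsilon_0$. The only zero of $\det\mathcal S$ there is the simple one at the origin. ∎

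### 5.3. Nonlinear stability

*Proof of Theorem 1.3.* Constants may now depend on $\delta$ and on the wave. We let $c$ depend on $T$, and in exchange require that $\pi(X)$, the coefficient of $\sin\zeta$ in $\eta$, vanishes. Since $\pi(X_\zeta)=-A\neq0$, a small translation arranges this initially. Let $\mathcal G(\dot\eta,\dot v,\dot c)$ denote the left-hand side of (2.3), as a function of the perturbation from the wave.

*Step 1: the linear problem.* The system has the form $\mathcal M(X)\,\mathsf dX+\mathcal N(X)=0$. Its linearisation therefore has Laplace transform
$$
\mathcal T(\omega)\dot X-k\dot c\,\mathcal MX_\zeta=f,\qquad\pi(\dot X)=0,
$$
and $\mathcal T(\omega)X_\zeta=\omega\mathcal MX_\zeta$. For $\omega\neq0$ the unique solution is
$$
\dot X=\mathcal T^{-1}f-\frac{\pi(\mathcal T^{-1}f)}{\pi(X_\zeta)}X_\zeta,\qquad \dot c=-\frac{\omega\,\pi(\mathcal T^{-1}f)}{k\,\pi(X_\zeta)}.
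$$
The residue of $\mathcal T^{-1}$ at $0$ has range spanned by $X_\zeta$, so both expressions are holomorphic there. Proposition 5.1 now gives, throughout $\operatorname{Re}\omega\ge-\kappa$,
$$
\|\dot\eta\|_{\mathcal X}+|\omega|\|\dot\eta\|_{\mathcal Y}+\|\dot v\|_{\mathcal V_\omega}+|\dot c|\lesssim\|f\|_{\mathcal Y\times\mathcal V_\omega'}.\tag{5.2}
$$

Let $\mathbb E$ and $\mathbb F$ be the spaces of perturbations and data supported in $T\ge-1$, with the phase condition imposed in $\mathbb E$. Their norms are the integrals over $\operatorname{Re}\omega=-\kappa$ of the two sides of (5.2), applied to Laplace transforms. A subscript $+$ denotes the closed subspaces supported in $T\ge0$. By (5.2), holomorphy and the Paley–Wiener theorem, $D\mathcal G(0):\mathbb E_+\to\mathbb F_+$ is invertible. Elements of $\mathbb E$ are continuous in $T$ with values in $\mathcal X\times\mathcal V\times\mathbb R$, and are $O(e^{-\kappa T})$.

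*Step 2: $\mathcal G:\mathbb E\to\mathbb F$ is analytic near $0$.* Products correspond to convolutions in $\operatorname{Im}\omega$. The surplus factors $e^{-\kappa T}$ are harmless, since they agree with a Schwartz function on $T\ge-1$. Young's inequality and Section 3 therefore handle every term without $\partial_T$.

The remaining terms are multiples of $\rho F^{\mathsf T}(\mathcal DU)e_r\,\partial_TR$ and $\rho F^{\mathsf T}\partial_T(QU)$. The first is controlled by $|\omega|\|\dot\eta\|_{\mathcal Y}$ and (3.2).

For the second, note that at fixed $\delta$ the weights of $\mathcal X$ and $\mathcal Y$ are comparable to $\langle\xi\rangle^{s+3/2}$ and $\langle\xi\rangle^{s+1/2}$. Hence
$$
|\omega|^{1/2}\big(|\dot\psi|_\infty+|\nabla\dot\psi|_\infty\big)\lesssim\|\dot\eta\|_{\mathcal X}+|\omega|\|\dot\eta\|_{\mathcal Y}.
$$
By Peetre's inequality, $F$ and $Q$ depend analytically on the perturbation as multipliers for the two norms $\int|\omega|^{\pm1/2}|\hat f|_2\,|d\omega|$. When $\rho>0$, the perturbation of $QU$ is finite in the norm with the plus sign. So $F^{\mathsf T}\partial_T(QU)$ is finite in the norm with the minus sign. This suffices, because $\|\rho f\|_{\mathcal V_\omega'}\lesssim|\omega|^{-1/2}|f|_2$.

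*Step 3: the initial data.* Let $(\dot\eta_0,\dot v_0)$ be the initial perturbation. For Stokes flow, $\dot v_0$ is supplied by Proposition 3.3. Choose $\dot\eta_1$ and $\dot c_0$ so that $\pi(\dot\eta_1)=0$ and the kinematic equation holds at $T=0$ with $\partial_T\eta=\dot\eta_1$. Fix $\chi_0\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and set
$$
Y_0=\chi_0(T)\,(\dot\eta_0+T\dot\eta_1,\ \dot v_0,\ \dot c_0),\qquad \mathcal R=\mathcal G(Y_0).
$$
For $\ell$ large, $\|Y_0\|_{\mathbb E}\lesssim d$. The residual $\mathcal R$ is smooth and compactly supported in $T$. The Laplace transform of $\mathbf 1_{T>0}\mathcal R$ is thus $\mathcal R(0)/\omega+O(d|\omega|^{-2})$ in $\mathcal Y\times\mathcal V'$.

The kinematic component of $\mathcal R(0)$ vanishes, and for Stokes flow so does the momentum component. If $\rho>0$, integration by parts in each phase writes the momentum component as
$$
\int f_1\cdot\varphi+\int_{r=a}f_2\cdot\varphi,\qquad |f_1|_2+\sum\langle\xi\rangle^s|(f_2)_\xi|\lesssim d.
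$$
Here $\|\varphi\|_{L^2}\lesssim|\omega|^{-1/2}\|\varphi\|_\omega$, and the trace inequality gives $\|\varphi\|_{L^2(r=a)}\lesssim|\omega|^{-1/4}\|\varphi\|_\omega$. In either case the transform is $O(d|\omega|^{-5/4})$ in $\mathcal Y\times\mathcal V'_\omega$. Hence $\|\mathbf 1_{T>0}\mathcal R\|_{\mathbb F}\lesssim d$.

*Step 4: conclusion.* Since $\mathcal G$ is local in time, the map $Y\mapsto\mathcal G(Y_0+Y)-\mathcal G(Y_0)$ takes $\mathbb E_+$ to $\mathbb F_+$. For small $d$, the implicit function theorem gives a unique small $Y\in\mathbb E_+$ with
$$
\mathcal G(Y_0+Y)-\mathcal G(Y_0)=-\mathbf 1_{T>0}\mathcal R,\qquad\|Y\|_{\mathbb E}\lesssim d.
$$
By continuity $Y(0)=0$. Thus $Y_0+Y$ solves the problem for $T>0$ with the prescribed data, and is $O(de^{-\kappa T})$. In particular, $h$ stays positive. The displacement $\int_0^T\dot c$ of the frame converges at the same rate, and its limit determines the translate. ∎

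## Appendix A. Expansion of the lift

*Proof of Lemma 4.3.* Primes denote $\partial_\zeta$, and we drop the subscript $0$ from $c,k,\beta$. The expansions below converge by Proposition 4.2. By translation symmetry, the coefficient of $A^j$ contains only the harmonics $j,j-2,\dots$. Dots stand for third harmonics of order $A^3$ and for terms of order $A^4$.

*The axisymmetric wave.* Let $h=1+\eta$ be the solution with $\varepsilon=0$. Integrating $\mathcal F_0=0$ once gives
$$
kh^3(\eta+k^2\eta'')'=J:=q+(c-S)\eta-\tfrac12S\eta^2
$$
for a constant $q$. At order $A^2$ we find $q=\frac14SA^2+O(A^4)$ and
$$
\eta=A\cos\zeta+\tfrac1{24}SA^2\sin2\zeta+\cdots.
$$
The first harmonics at order $A^3$ read
$$
-(1-k^2)A\sin\zeta-\tfrac38SA^3\cos\zeta=(c-S)A\cos\zeta-\tfrac1{48}S^2A^3\sin\zeta.
$$
This gives the stated expansions of $c$ and $k^2$.

*The eccentric perturbation.* At $\varepsilon=0$, rotation symmetry gives $\partial_\varepsilon h=-f(\zeta)\cos\theta$ with $\operatorname{mean}f=1$. Parity gives $\partial_\varepsilon c=\partial_\varepsilon k=0$. Differentiating $\mathcal F_0=0$ therefore yields
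$$
k(Vf)'+k^2(N\Pi')'-N\Pi=0,\qquad \Pi=k^2f''+\partial_\varepsilon\beta,\tag{A.1}
$$
where $N=h^3$ and $V=Sh-c+3J/h$. Explicitly,
$$
\begin{aligned}
N&=1+3A\cos\zeta+A^2\big(\tfrac32+\tfrac32\cos2\zeta+\tfrac S8\sin2\zeta\big)+A^3\big(\tfrac34\cos\zeta+\tfrac S8\sin\zeta\big)+\cdots,\\
V&=SA\cos\zeta+A^2\big(\tfrac{3S}8-\tfrac{3S}4\cos2\zeta+\tfrac{S^2}{24}\sin2\zeta\big)-A^3\big(\tfrac{3S}4\cos\zeta+\tfrac{S^2}{16}\sin\zeta\big)+\cdots.
\end{aligned}
$$
Let a subscript $j$ denote the coefficient of $A^j$, and put $\mathsf L_j\Pi=(N_j\Pi')'-N_j\Pi$. At order zero, $\Pi_0=0$ and $f_0=1$.

At order $A$, (A.1) reads $\mathsf L_0\Pi_1=S\sin\zeta$. Hence
$$
\Pi_1=-\tfrac S2\sin\zeta,\qquad f_1=\tfrac S2\sin\zeta.
$$

At order $A^2$, we have
$$
(V_2+V_1f_1)'=\tfrac{3S}2\sin2\zeta+\tfrac{7S^2}{12}\cos2\zeta,\qquad \mathsf L_1\Pi_1=\tfrac{9S}4\sin2\zeta.
$$
Since $\mathsf L_0=-5$ on second harmonics,
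$$
\Pi_2=\tfrac{3S}4\sin2\zeta+\tfrac{7S^2}{60}\cos2\zeta,\qquad f_2=-\tfrac14\Pi_2.
$$

At order $A^3$, only the coefficient of $\cos\zeta$ is needed. In $(V_3+V_2f_1+V_1f_2)'$ it is
$$
\big(-\tfrac1{16}+\tfrac38-\tfrac3{32}\big)S^2=\tfrac7{32}S^2.
$$
In $\mathsf L_1\Pi_2$ it is $-\frac92\cdot\frac7{60}S^2=-\frac{21}{40}S^2$. Neither $\mathsf L_2\Pi_1$ nor the correction to $k$ contributes. Since $\mathsf L_0=-2$ on first harmonics, the coefficient of $\cos\zeta$ in $\Pi_3$ is
$$
\tfrac12\big(\tfrac7{32}-\tfrac{21}{40}\big)S^2=-\tfrac{49}{320}S^2.
$$

Finally, averaging (A.1) gives
$$
\partial_\varepsilon\beta=\operatorname{mean}\Pi=-\operatorname{mean}\big((N-1)\Pi\big).
$$
The coefficient of $A^2$ is $-\operatorname{mean}(N_1\Pi_1)=0$. The coefficient of $A^4$ is
$$
-\operatorname{mean}(N_1\Pi_3+N_2\Pi_2+N_3\Pi_1)=\Big(\frac{147}{640}-\frac{86}{640}+\frac{20}{640}\Big)S^2=\frac{81}{640}S^2.
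$$
As $\partial_\varepsilon\beta$ is even in $A$, this completes the proof. ∎
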